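# Entanglement renormalization for rational conformal field theories, with subpolynomial bond dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vacuum of a diagonal rational conformal field theory in 1+1 dimensions is approximated by a scale-invariant binary MERA. Bond dimension $(N/\varepsilon)^{o(1)}$ gives error $\varepsilon$ on all bounded observables in an interval of $N$ lattice spacings. Matrix product states need bond dimension $N^{\Omega(1)}$ for the same task. The result covers the diagonal unitary minimal models and Wess–Zumino–Witten models, and it uses no free-field realization.

## 1. Introduction

The multiscale entanglement renormalization ansatz (MERA) [1] reproduces interacting conformal field theories (CFTs) accurately in numerical work [2]. Witteveen, Scholz, Swingle and Walter [5] proved an approximation theorem for the free Dirac field. They call the extension to interacting models "a challenging open problem" and add: "It is not at all clear that this is possible." We solve this problem for diagonal rational theories.

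### Previous results

- **Free theories.** Wavelets give MERA circuits for free fermions and bosons [3–6]. The error bound of [5] depends on the accuracy of a pair of wavelet filters, whose decay with the bond dimension is observed there numerically. Cirac and Trivedi [7] use wavelets to obtain PEPS of polynomial bond dimension for critical free fermions.
- **Rational theories, finite bond dimension.** König and Scholz [8] approximate correlation functions by matrix product networks, with bond dimension polynomial in the inverse error. These networks are not renormalization circuits.
- **Rational theories, infinite bond dimension.** Cheng, Chen, Gu and Hung [9] construct fixed-point tensors for Euclidean path integrals. Jones, Sopenko and Thorngren [10, Theorem E] prove that the observable algebra of a diagonal rational CFT is a chain of infinite type I factors. That theorem concerns the algebra and gives no truncation bound for the vacuum.

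### Results

Let $A$ be a diffeomorphism covariant conformal net on the circle. We assume that it is *completely rational*: split, strongly additive, and of finite two-interval index [12]. We also assume:

**(H)** In every irreducible sector, $\operatorname{Tr}e^{-\beta L_0}<\infty$ for all $\beta>0$. In the vacuum sector, $\operatorname{Tr}e^{-\beta L_0}\le e^{C/\beta}$ for $0<\beta\le1$.

The Virasoro nets with $c<1$ and the WZW nets are examples [18, 19], with (H) following from modularity of characters [20]. By the recent preprint [21], so is the net of every simple unitary strongly rational vertex operator algebra. Our proofs do not use [21].

Let $B$ be the diagonal (Longo–Rehren) two-dimensional CFT built from $A$. For an interval $J\subset\mathbb R$, let $B(J)$ be the von Neumann algebra of the double cone over $J$. It includes the non-chiral observables. Let $\omega$ be the vacuum state.

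A *lattice* is a family of commuting type I factors $F_j$, $j\in\mathbb Z$, which are the integer translates of $F_0$ and satisfy
$$B([j+\tfrac18,k+\tfrac78])\subset F_j\otimes\dots\otimes F_k\subset B([j-\tfrac18,k+\tfrac98])\qquad(j\le k).$$
A projection of rank $\chi$ in $F_0$, together with its translates, defines a spin chain with sites $\mathbb C^\chi$. Local CFT observables compress to local matrices. Thus a state of the sites $-1,\dots,N$ defines a normal state on $B([0,N])$.

A *binary MERA* is given by an isometry $w:\mathbb C^\chi\to\mathbb C^\chi\otimes\mathbb C^\chi$, a unitary $u$ on $\mathbb C^\chi\otimes\mathbb C^\chi$, and a state of three sites $-1,0,1$. One layer maps the sites $-1,\dots,M$ to the sites $-1,\dots,2M$ as follows:

1. Apply $w$ to each site $j$, producing legs $2j$ and $2j+1$.
2. Discard the two outermost legs.
3. Apply $u$ to each pair $(2j-1,2j)$.

After $n$ layers we obtain a state $\omega_n$ of the sites $-1,\dots,N$, where $N=2^n$. This circuit is the causal cone of those sites in the usual infinite network.

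**Theorem 1.** For every $\theta>0$ there is a constant $C_\theta$ with the following property. For every $\eta\in(0,\frac12)$ there are a lattice and a binary MERA with $\chi\le C_\theta\eta^{-\theta}$ such that, for all $n\ge1$ and all $X\subset\{-1,\dots,2^n\}$,
$$\big\|(\omega_n-\omega)|_{\bigotimes_{j\in X}F_j}\big\|\le 72\,\eta\,\min(2^n,\ n|X|).$$

In particular, $\chi=(N/\varepsilon)^{o(1)}$ gives $|\omega_n(x)-\omega(x)|\le\varepsilon\|x\|$ for every $x\in B([0,N])$. For observables on $k$ sites at arbitrary positions, $\chi=(k\log N/\varepsilon)^{o(1)}$ suffices. The tensors do not depend on $n$, so each intermediate layer approximates the vacuum at its own length scale.

**Theorem 2.** There are $\varepsilon_0,\kappa,c_0>0$ such that the following holds for every lattice and every $N=2^n$. If an open-boundary matrix product state of bond dimension $\chi$ is within $\varepsilon_0$ of $\omega$ in norm on $B([0,N])$, then $\chi\ge c_0N^\kappa$.

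Theorem 1 is an existence theorem, and $C_\theta$ is not explicit. As with wavelet circuits, the discretization depends on the accuracy. We make no claim about ground states of a prescribed spin Hamiltonian.

### Method

We start from the operator-algebraic renormalization used by Stottmeister and Osborne for the Ising model [11]. There a renormalization step is an inclusion of observable algebras, given by the refinement equation of a compactly supported scaling function. Its dual is a MERA layer, and regularity of the scaling function yields the error bounds.

A general CFT has no one-particle space on which to use a scaling function. We replace the scaling function by a type I factor, and the refinement equation remains exact (§3). The main work is to choose this factor so that the vacuum has small approximate rank on every leg. We obtain small rank by applying a non-unitary local operator (§§4–5). We then give that operator an analogue of Daubechies' vanishing moments [23], which lets us replace it by a unitary (§6). The thermal picture behind §5 is that of Ohmori–Tachikawa and Cardy–Tonni [24].

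## 2. Background

### 2.1 The chiral net

The algebras $A(I)$ are type III factors on a separable Hilbert space. They satisfy Haag duality, and their vacuum modular groups are the Möbius dilations of $I$ [16]. A diffeomorphism supported in $I$ is implemented by a unitary in $A(I)$.

Consequently $A(Y)$ is defined for any oriented compact smooth arc $Y$. Any oriented smooth loop has a *vacuum representation* of its arc algebras, obtained by identifying the loop with $S^1$. This representation is unique up to unitary equivalence.

We use three further facts.

**Stress tensor** [15, 17]. The flow of a smooth real vector field $f$ has a self-adjoint generator $T(f)$ with zero vacuum expectation. It is affiliated with $A(I)$ if $\operatorname{supp}f\subset I$. The space $C^\infty(L_0)$ is a common core, on which $T$ is linear in $f$. The diffeomorphism unitaries $U(\gamma)$ preserve this core, and
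$$U(\gamma)T(f)U(\gamma)^*-T(\gamma_*f)\ \text{ is a scalar of modulus }\ \frac c{24\pi}\Big|\int f\,\{\gamma,\zeta\}\,d\zeta\Big|. \tag{1}$$
Here $\zeta$ is the projective coordinate on $S^1=\mathbb R\cup\{\infty\}$, and the braces denote the Schwarzian derivative.

**Energy inequality** [15]. For smooth compactly supported $f\ge0$,
$$T(f\partial_\zeta)\ge-\frac c{12\pi}\int(\partial_\zeta\sqrt f)^2\,d\zeta. \tag{2}$$

**Dilation identity** [14, §2]. Take a positive energy representation of the universal cover of the Möbius group. Let $\Delta$ be the geometric modular operator of $[-1,1]$, and let $U_\delta$ implement $\zeta\mapsto\delta\zeta$. Then
$$\Delta^{1/4}U_\delta\,\xi=\delta^{L_0}\Delta^{1/4}\xi\qquad(0<\delta\le1,\ \xi\in\operatorname{Dom}\Delta^{1/4}). \tag{3}$$

### 2.2 The two-dimensional theory

We use the folded description of $B$ from [12] and [13, §3].

Take two copies of the line: an upper strand oriented to the right and a lower strand oriented to the left. Their projective coordinates are $x$ and $-x$. For a compact interval $J$, let $J^\pm$ be its two copies and put $\mathcal A(J)=A(J^+)\otimes A(J^-)$.

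Join the left ends of $J^\pm$ by an arc, and likewise the right ends, to form a loop $S$. In the vacuum representation of $S$, let $\mathcal N_x$ be the algebra of the arc to the left of $x\in J$. Then
$$B([x,y])=\mathcal N_x'\cap\mathcal N_y\qquad([x,y]\subset J).$$

This algebra is canonically independent of $S$. Indeed, two such loops are related by a diffeomorphism fixing $[x,y]^\pm$. Two choices of this diffeomorphism differ by one implemented in $\mathcal N_x\cdot\mathcal N_y'$.

Algebras of intervals with disjoint interiors commute. Translations and the dilations $\alpha_\delta$ act on $B$, implemented locally by diffeomorphisms of the strands. So does the *half-turn*, which sends $x$ to $-x$ and exchanges the strands. We also allow $J=[0,\infty]$, with smooth coordinate $1/x$ at infinity.

The inclusion $\mathcal A(J)\subset B(J)$ is irreducible and has finite index, so it has a unique conditional expectation. These expectations are compatible with inclusions of intervals, by uniqueness and strong additivity. The state $\omega$ is the expectation followed by the product of the two chiral vacua. It is invariant under the symmetries above. By Takesaki's theorem, its modular group restricts to the geometric one on $\mathcal A(J)$.

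The vacuum Hilbert space of $B$ is the finite sum $\mathcal H=\bigoplus_\lambda H_\lambda\otimes H_{\bar\lambda}$ over the sectors of $A$, with the natural Möbius action on each summand. The vacuum vector $\Omega$ is cyclic and separating for the local algebras [13], whose modular groups are geometric [16].

By (H), $L=L_0+\bar L_0$ has compact resolvent. Its kernel is $\mathbb C\Omega$. Write $B_\varrho=B([-\varrho,\varrho])$, and let $\Delta$ be the modular operator of $B_1$. Put $\Theta(x)=\Delta^{1/4}x\Omega$. Applying (3) in both tensor factors gives
$$\Theta(\alpha_\delta x)=\delta^L\,\Theta(x),\qquad\|\Theta(x)\|\le\|x\|\qquad(x\in B_1,\ 0<\delta\le1). \tag{4}$$
For $x'\in B_1'$ we have $\|\Delta^{-1/4}x'^*\Omega\|\le\|x'\|$. Hence
$$|\langle\Omega,x'x\Omega\rangle|\le\|x'\|\,\|\Theta(x)\|. \tag{5}$$

### 2.3 Modular theory

We write the standard form of a von Neumann algebra $M$ as $L^2(M)$ and use the noncommutative Hölder inequality [22]. For faithful normal states, $\Delta_{\varphi,\nu}^z\xi=\varphi^z\xi\nu^{-z}$. The Connes cocycle $v_t=\varphi^{it}\nu^{-it}\in M$ satisfies $\sigma^\varphi_t=\operatorname{Ad}v_t\circ\sigma^\nu_t$.

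We also use Uhlmann's inequality for vector functionals:
$$\inf_{V\in M\text{ unitary}}\|V\xi-\xi'\|^2\le\|(\omega_\xi-\omega_{\xi'})|_{M'}\|. \tag{6}$$
It follows from polar decomposition of the two vectors, the Araki–Powers–Størmer inequality and the Russo–Dye theorem.

## 3. An exact MERA and its truncation

A *cut in $[x,y]$* is a type I factor $\mathfrak c$ with $\mathcal N_x\subset\mathfrak c\subset\mathcal N_y$. Cuts exist by the split property. Unitaries in $\mathcal N_x$ and $\mathcal N_y'$ normalize $\mathfrak c$, so a cut is independent of the auxiliary loop. Translations and dilations act on cuts. So does the half-turn, provided we also take the commutant.

Let $\mathfrak c$ be a cut in $[x,y]$ and $\mathfrak d$ a cut in $[x',y']$, with $y<x'$. Then
$$F(\mathfrak c,\mathfrak d)=\mathfrak c'\cap\mathfrak d$$
is a type I$_\infty$ factor between $B([y,x'])$ and $B([x,y'])$. For three successive cuts,
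$$F(\mathfrak c,\mathfrak e)=F(\mathfrak c,\mathfrak d)\otimes F(\mathfrak d,\mathfrak e).$$

Fix a cut $\mathfrak c$ in $[-\frac18,\frac18]$. Let $\mathfrak c_{m,j}$ be its image under $x\mapsto2^m(x+j)$, and define
$$F_{m,j}=F(\mathfrak c_{m,j},\mathfrak c_{m,j+1}),$$
$$G_{m,2j}=F(\mathfrak c_{m+1,j},\mathfrak c_{m,2j+1}),\qquad G_{m,2j+1}=F(\mathfrak c_{m,2j+1},\mathfrak c_{m+1,j+1}).$$
The factors $F_j=F_{0,j}$ form a lattice, of the kind obtained in [10]. We have the refinement equations
$$F_{m+1,j}=G_{m,2j}\otimes G_{m,2j+1},\qquad G_{m,2j-1}\otimes G_{m,2j}=F_{m,2j-1}\otimes F_{m,2j}. \tag{7}$$

Identify each of $F_{0,0},G_{0,0},G_{0,1}$ with the bounded operators on a Hilbert space $\mathfrak h$. Transport these identifications by translations and dilations. The equations (7) are then implemented by unitaries $w:\mathfrak h\to\mathfrak h^{\otimes2}$ and $u:\mathfrak h^{\otimes2}\to\mathfrak h^{\otimes2}$ that do not depend on $m$ or $j$.

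This is an exact MERA with infinite-dimensional legs. If its top state is the vacuum on $F_{n,-1}\otimes F_{n,0}\otimes F_{n,1}$, then all legs carry the vacuum. By dilation invariance, the top density matrix is independent of $n$.

The next proposition is proved in §§4–6.

**Proposition 3.** For $\theta>0$ and $\eta\in(0,\frac12)$, the cut $\mathfrak c$ can be chosen so that each of $F_{0,0},G_{0,0},G_{0,1}$ contains a projection $P$ with
$$\operatorname{rank}P\le C_\theta\eta^{-\theta},\qquad\omega(1-P)\le\eta^2 .$$

**Proof of Theorem 1.** Enlarge the three projections to a common rank $\chi$ and transport them to all legs.

For a gate $g\in\{u,w\}$, let $\Pi$ and $\Pi'$ be the products of the projections on its input and output legs. Put $t=\Pi'g\Pi$. Since $\operatorname{rank}\Pi\le\operatorname{rank}\Pi'$, we can write $t=\tilde g|t|$ with $\tilde g$ an isometry from $\operatorname{ran}\Pi$ into $\operatorname{ran}\Pi'$. Extend $\tilde g$ by zero. The maps $\tilde u,\tilde w$ are our finite-dimensional gates, and $\tilde u$ is unitary because the two ranks agree.

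Let $\psi$ purify the exact state just before $g$ acts. Both $\|(1-\Pi)\psi\|$ and $\|(1-\Pi')g\psi\|$ are at most $\sqrt2\,\eta$. Thus $\|(t-g)\psi\|\le2\sqrt2\,\eta$. Since $(1-s)^2\le1-s^2$ on $[0,1]$,
$$\|(\tilde g-t)\psi\|=\|(\Pi-|t|)\psi\|\le\|(1-\Pi')g\Pi\psi\|\le2\sqrt2\,\eta .$$
Hence $\|(\tilde g-g)\psi\|\le6\eta$.

Define the new top state by projecting the exact one and normalizing. This moves its purification by at most $2\sqrt3\,\eta$.

Only the $k$ gates in the causal cone of $X$ affect the state on $X$. In the identity
$$\tilde g_k\cdots\tilde g_1-g_k\cdots g_1=\sum_i\tilde g_k\cdots\tilde g_{i+1}(\tilde g_i-g_i)g_{i-1}\cdots g_1,$$
each difference acts on an exact state. The final vectors therefore differ by at most $6\eta(k+1)$, and the states by at most $12\eta(k+1)$.

The whole circuit has $2(N-1)+3n\le5N$ gates. The causal cone of one site contains at most three consecutive sites and five gates per layer. Thus $k\le5\min(N,n|X|)$. ∎

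## 4. Domination by the vacuum bounds the energy

This section concerns only the chiral net. Let $\nu$ be its vacuum state on $M=A([0,\infty])$, with vector $\Omega_0$. Use the *modular coordinate* $s$ given by $\zeta=e^{2\pi s}$.

**Lemma 4.** Let $\ell\ge1$. Let $k:\mathbb R\to[0,1]$ be smooth, with $\|k\|_{C^2}\le C_0$ and support in an interval of length $C_0\ell$. Put $g=k^2/2$. There is a constant $C$, depending only on $C_0$ and $c$, such that $X=T(g\partial_s)+C\ell$ is nonnegative and
$$\sigma(X)\le\mu\,\big(4\log(\Lambda/\mu)+2C\ell\big)$$
for every positive functional $\sigma\le\Lambda\nu$ on $M$ of mass $\mu=\sigma(1)>0$.

**Proof.** By (2),
$$T(g\partial_s)\ge-\frac c{24\pi}\int(\pi k+k')^2ds,$$
so $X\ge0$ for large $C$.

*Step 1: a relative modular operator.* Extend $\partial_s=2\pi\zeta\partial_\zeta$ to the circle, and extend $g$ by zero to $\zeta<0$. Put $K=T(\partial_s)$ and $\tilde K=T((1-g)\partial_s)$. Then $\Delta_\nu=e^{-K}$.

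Define $\gamma$ on $\zeta>0$ by $\gamma'(s)=(1-g(s))^{-1}$, with $\gamma(s)=s$ near $-\infty$. Extend it to an odd function of $\zeta$. It is linear near $\zeta=0$ and $\zeta=\infty$, so it is a smooth diffeomorphism of the circle.

Let $\Phi=U(\gamma)^*\Omega_0$, and let $\varphi$ be its state on $M$. The modular group of $\varphi$ is $\operatorname{Ad}e^{-it\tilde K}$. The cocycle $e^{-it\tilde K}e^{itK}$ lies in $M$, because it implements a diffeomorphism supported in $[0,\infty]$. Since $M$ is a factor, it equals the Connes cocycle up to a character. Therefore
$$\Delta_{\varphi,\nu}=e^{-(\tilde K+d)}\quad\text{for some }d\in\mathbb R .$$

We have $\Phi=\varphi^{1/2}v$ for a unitary $v\in M$, so $\|\Delta_{\varphi,\nu}^{-1/2}\Phi\|=\|v\nu^{1/2}\|=1$. Jensen's inequality gives $d\le-\langle\Phi,\tilde K\Phi\rangle$. On each half-line,
$$\{\gamma,\zeta\}\,d\zeta^2=\big(\{\gamma,s\}-2\pi^2(\gamma'(s)^2-1)\big)\,ds^2 .$$
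The coefficient on the right is uniformly bounded and is supported in $\operatorname{supp}g$. By (1), $d\le C\ell$.

*Step 2: smooth vectors.* Operator monotonicity gives $\sigma^{1/2}\le\Lambda^{1/2}\nu^{1/2}$. Thus
$$\psi:=\sigma^{1/2}=\nu^{1/4}x\nu^{1/4}\quad\text{with }x\in M,\ \|x\|^2\le\Lambda .$$
By Hölder's inequality, both
$$\Delta_\nu^{-1/4}\psi=x\nu^{1/2}\qquad\text{and}\qquad\Delta_{\varphi,\nu}^{1/4}\psi=\varphi^{1/4}\nu^{1/4}x$$
have squared norm at most $\Lambda$. If $\psi\in C^\infty(L_0)$, Jensen's inequality yields
$$\langle\psi,K\psi\rangle\le2\mu\log(\Lambda/\mu),\qquad-\langle\psi,(\tilde K+d)\psi\rangle\le2\mu\log(\Lambda/\mu).$$
Since $K-\tilde K=T(g\partial_s)$ on $C^\infty(L_0)$, adding these proves the bound.

*Step 3: general vectors.* Apply (3), conjugated by a quarter rotation of the circle. It shows that $e^{-\epsilon L_0}\psi=\nu^{1/4}x_\epsilon\nu^{1/4}$, where $x_\epsilon\in M$ is a Möbius transform of $x$. The estimates of Step 2 apply to these smooth vectors. Let $\epsilon\to0$ and use lower semicontinuity of the closed form of $X$. ∎

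## 5. Local operators that produce small rank

### 5.1 The factor between two cuts

Let $\mathfrak c$ be a cut in $[x,y]$. Write the vacuum space of the auxiliary loop $S$ as $H_1\otimes H_2$, with $\mathfrak c$ acting on $H_1$. Let $Y$ be the arc of $S$ to the right of $y$. Then $A(Y)=\mathcal N_y'$ acts on $H_2$.

Close $Y$ to a loop $S'$ by a new arc drawn over $[x,y]$, which we call a *cap*. All nonzero separable normal representations of a type III factor are equivalent. We may therefore identify $H_2$ with the vacuum space of $S'$, compatibly with $A(Y)$. Haag duality gives
$$\mathfrak c'\cap\mathcal N_z=A(Y_z),\qquad Y_z=\text{cap}\cup[y,z]^+\cup[y,z]^-\qquad(z\ge y). \tag{8}$$
We fix this identification and transport it along with the cut. The left side of a cut is capped in the same way.

**Lemma 5.** Let $\mathfrak c,\mathfrak d$ be cuts in $[x,y]$ and $[x',y']$, with $y<x'$. Let $O$ be the loop formed by $[y,x']^\pm$ and the two adjacent caps. Then $F(\mathfrak c,\mathfrak d)$ is the algebra of all bounded operators on the vacuum space of $O$, compatibly with (8) and its mirror image.

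**Proof.** The two cuts factor the vacuum space of $S$ as $H_1\otimes H_O\otimes H_3$. Choose a diffeomorphism $\gamma:S\to S'$ that fixes $Y$ pointwise. It is implemented by a unitary
$$W:H_1\otimes H_O\otimes H_3\to H_O\otimes H_3 .$$
This unitary intertwines $A(Y)\supset\mathfrak d'$, so $W=W_0\otimes1$.

The space $H_1\otimes H_O$ is the vacuum space of the loop $S''$ obtained by capping the left side of $\mathfrak d$. Extending $\gamma$ by the identity on that cap gives a diffeomorphism $S''\to O$. The unitary $W_0$ implements it on the arc to the left of $x'$, by construction. It also implements it on the arc to the right of $y$, whose algebra lies in $A(Y)$. These two arcs cover $S''$. ∎

### 5.2 Smoothed cocycles

Fix once and for all a cut $\mathfrak c_+$ in $[1,2]$, with its cap. Let $\mathfrak c_-$ in $[-2,-1]$ be its image under the half-turn. By (8),
$$M:=B([0,\infty])=(\mathcal N_0'\cap\mathfrak c_+)\otimes A(Y_\infty).$$

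Choose a diffeomorphism $\zeta:Y_\infty\to[0,\infty]$ that equals $x$ on the upper strand and $1/x$ on the lower strand. Let $\nu$ be the chiral vacuum state in this coordinate. Let $\varphi$ be the product of a faithful normal state on the first factor with $\nu$. Put
$$v_t=\varphi^{it}\omega^{-it}\in M,\qquad a(h)=\int h(t)\,v_t\,dt\qquad(h\in L^1(\mathbb R)).$$

**Lemma 6.**

(a) $v_t\in B([0,2e^{4\pi|t|}])$.

(b) Suppose $h$ is a Gaussian or $\hat h\in C_c^\infty$. Then $\omega(a(h)^*\,\cdot\,a(h))\le\|h(\cdot-i/2)\|_1^2\;\nu$ on $A(Y_\infty)$.

**Proof.** (a) On $\mathcal A([2e^{2\pi|t|},\infty])$, both $\sigma_t^\varphi$ and $\sigma_t^\omega$ dilate the upper strand by $e^{-2\pi t}$ and the lower strand by $e^{2\pi t}$. Hence $v_t$ commutes with the image of this algebra. The image contains $\mathcal A([z,\infty])$ for $z=2e^{4\pi|t|}$. By strong additivity, $\mathcal A([z,\infty])$ and $\mathcal N_\infty'$ generate $\mathcal N_z'$. So $v_t\in\mathcal N_0'\cap\mathcal N_z$.

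(b) Shifting the contour by $-i/2$ gives
$$a(h)\,\omega^{1/2}=\int h(t)\,\varphi^{it}\omega^{1/2-it}\,dt=\varphi^{1/2}\,a\big(h(\cdot-i/2)\big).$$
The last factor has norm at most $\|h(\cdot-i/2)\|_1$. ∎

For $0<\tau\le1$, let $h_\tau$ be the centred Gaussian density of variance $\tau^2$. Fix a smooth function $\vartheta:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For integers $p\ge1$ put $h_{\tau,p}(t)=h_\tau(t)\vartheta(t/p)$.

Let $a_{\tau,p}$ be the product of $a(h_{\tau,p})$ and its image under the half-turn. The two factors are commuting contractions, and $a_{\tau,p}\in B_{2e^{4\pi p}}$.

### 5.3 The rank bound

Let $\delta=e^{-\ell}$ and $\delta_1,\delta_2\in\{\delta,2\delta\}$. Let $\beta_1,\beta_2$ be the actions of $x\mapsto\delta_1x$ and $x\mapsto1+\delta_2x$. Put $F=F(\beta_1\mathfrak c_+,\beta_2\mathfrak c_-)$.

**Proposition 7.** There is a constant $C_1$ with the following property. Fix $D\ge1$ and $\tau_1,\tau_2\in(0,1]$, and let $\delta$ be sufficiently small. Suppose that $p\ge\ell/20$ and $2\delta e^{4\pi p}\le\frac18$. Put
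$$\Psi=\beta_1(a_{\tau_1,p})\,\beta_2(a_{\tau_2,p})\,\Omega .$$
Then there is a projection $P\in F$ with
$$\operatorname{rank}P\le\delta^{-C_1\sqrt D},\qquad\|(1-P)\Psi\|\le\delta^D .$$

**Proof.** Constants written $C$ or $O(\cdot)$ are independent of $D,\tau_1,\tau_2,p,\delta$. The required smallness of $\delta$ may depend on $D,\tau_1,\tau_2$.

*Step 1: a Hamiltonian on $O$.* Let $O$ be the loop of Lemma 5 for $F$. Let $O_1$ be its arc over $x\le\frac34$, and $O_2$ its arc over $x\ge\frac14$.

The arc $O_1$ is the dilate of $Y_R$, where $R=3/(4\delta_1)$, and $\zeta(Y_R)=[1/R,R]$. The modular coordinate $s_1$ of $\nu$ on this arc is given by
$$e^{2\pi s_1}=\frac{\zeta-1/R}{1-\zeta/R}.$$
On the upper and lower strands of $O_1$,
$$\partial_{s_1}=\pm\frac{2\pi}{1-R^{-2}}\Big(x-\frac{\delta_1}R\Big)\Big(1-\frac{4x}3\Big)\partial_x .$$
For $\frac13\le x\le\frac23$, this coefficient is bounded away from zero and has bounded derivatives, uniformly in $\delta$. The part of $O_1$ over $x\le\frac23$ has $s_1$-length $\ell/\pi+O(1)$. Define $s_2$ on $O_2$ by the half-turn.

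Fix smooth functions $k_1,k_2\ge0$ of $x$ with $k_1^2+k_2^2=1$, such that $k_1=1$ for $x\le\frac13$ and $k_1=0$ for $x\ge\frac23$. Lemma 4 applies to $k_i$ in the coordinate $s_i$. It gives operators $X_i\ge0$ affiliated with $A(O_i)$.

The vector field
$$f=\tfrac12\big(k_1^2\,\partial_{s_1}+k_2^2\,\partial_{s_2}\big)$$
is strictly positive on $O$. Its flow has period $\mathcal P=4\ell/\pi+O(1)$. Identify $O$ with $S^1$ by the angle $2\pi t/\mathcal P$, where $t$ is the flow time. Then $T(f)=(2\pi/\mathcal P)L_0$.

On $\operatorname{supp}k_i$, the Schwarzian between the projective coordinates $\tan(\pi t/\mathcal P)$ and $e^{2\pi s_i}$ is
$$\big(2\pi^2\mathcal P^{-2}\,t'(s_i)^2+\{t,s_i\}+2\pi^2\big)\,ds_i^2 .$$
Its coefficient is uniformly bounded: $t'(s_i)=2$ outside $\frac13\le x\le\frac23$, and the uniform bounds above apply inside. By (1), $T(f)-X_1-X_2$ is a scalar of size $O(\ell)$ on $C^\infty(L_0)$.

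The form sum of $X_1$ and $X_2$ is a self-adjoint extension of their sum on this domain. Since the domain is a core for $T(f)$, we obtain the identity of closed forms
$$T(f)=X_1+X_2+O(\ell). \tag{9}$$

*Step 2: an energy bound.* Let $\rho$ be the functional of $\Psi$ on $F$. We claim that
$$0\le\sigma\le\rho,\quad\mu:=\sigma(1)\ge\delta^{2D}\quad\Longrightarrow\quad\sigma(T(f))\le C_2D\ell\,\mu, \tag{10}$$
with $C_2$ independent of all parameters. By (9) and symmetry, it suffices to bound $\sigma(X_1)$.

Write $\tau=\tau_1$. The vector $\Psi$ is obtained from $\Omega$ by four commuting contractions. All except $\beta_1(a(h_{\tau,p}))$ commute with $B([0,\frac34])\supset A(O_1)$. After undoing $\beta_1$, we therefore have
$$\sigma\le\omega\big(a(h_{\tau,p})^*\,\cdot\,a(h_{\tau,p})\big)\quad\text{on }A(Y_R).$$
So on $A(Y_R)$, $\sigma$ is represented in $L^2(M)$ by the vector $z\,a(h_{\tau,p})\omega^{1/2}$, for some contraction $z\in A(Y_R)'$.

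Put $r=h_\tau-h_{\tau,p}$. Each Schwartz seminorm of $r$ is at most $C_\tau e^{-p^2/10}$. A smooth partition of unity in frequency gives $r=\sum_{j\in\mathbb Z}r_j$, where $\hat r_j$ is supported in $[j-1,j+1]$ and
$$\|r_j\|_1\le\epsilon_j,\qquad\|r_j(\cdot-i/2)\|_1\le\epsilon_je^{|j|/2},\qquad\epsilon_j=C_\tau e^{-p^2/10}(1+|j|)^{-2}.$$
By Lemma 6(b), the functional of $a(r_j)\omega^{1/2}$ on $A(Y_R)$ is dominated by $\epsilon_j^2e^{|j|}\nu$. Its mass is at most $\epsilon_j^2$. Lemma 4 gives
$$\|X_1^{1/2}a(r_j)\omega^{1/2}\|^2\le C\epsilon_j^2\,(|j|+\ell).$$
Sum the square roots over $j$ and use $p\ge\ell/20$. For small $\delta$, both $\|a(r)\|$ and $\|X_1^{1/2}a(r)\omega^{1/2}\|$ are then at most $\delta^D/4\le\sqrt\mu/4$.

It follows that the squared norm of $z\,a(h_\tau)\omega^{1/2}$ lies in $[\mu/2,2\mu]$. By Lemma 6(b), its functional on $A(Y_R)$ is dominated by $\Lambda_\tau\nu$, where $\Lambda_\tau=e^{1/(4\tau^2)}$. Lemma 4 gives
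$$\|X_1^{1/2}z\,a(h_\tau)\omega^{1/2}\|^2\le2\mu\big(4\log(2\Lambda_\tau)+8D\ell+2C\ell\big).$$
Once $\ell\ge\log(2\Lambda_\tau)$, the right side is $O(D\ell\mu)$. Since $z$ commutes with $X_1$, the triangle inequality proves (10).

*Step 3: counting states.* Let $Q$ be the spectral projection of $T(f)$ for $[0,2C_2D\ell]$, and let $q$ be its rank. On its range, $L_0\le CD\ell^2$. Taking $\beta=1/(\sqrt D\,\ell)$ in (H) gives
$$q\le e^{C\sqrt D\,\ell}.$$
By Markov's inequality, every $\sigma$ in (10) satisfies $\sigma(Q)\ge\mu/2$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of the density matrix of $\rho$, and put $\mu_j=\sum_{i>4qj}\lambda_i$. Every eigenvalue contributing to $\mu_{j+1}$ is at most $\mu_j/(4q)$.

Suppose $\mu_{j+1}\ge\delta^{2D}$. Let $\sigma$ be the part of $\rho$ with these eigenvalues. Then
$$\frac{\mu_{j+1}}2\le\sigma(Q)\le q\cdot\frac{\mu_j}{4q},\qquad\text{so}\qquad\mu_{j+1}\le\frac{\mu_j}2 .$$
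Since $\mu_0\le1$, we get $\mu_j\le\delta^{2D}$ for $j=\lceil3D\ell\rceil$. Let $P$ project onto the first $4qj$ eigenvectors. Its rank is at most $\delta^{-C_1\sqrt D}$ for small $\delta$. ∎

## 6. Vanishing moments

The operators $a_{\tau,p}$ are not unitary, so they change the state far from the cut. We now correct this to any prescribed order, at the cost of a constant factor in the rank.

Fix $D\ge1$. In this section constants $C_D$ may depend on $D$ but not on $\delta$.

### 6.1 Filters

Let $\Pi_D$ be the spectral projection of $L$ for $[0,D)$. It has finite rank. For $\varrho\ge1$ and $x\in B_\varrho$, define the *moment vector*
$$m(x)=\varrho^L\,\Pi_D\,\Theta(\alpha_{1/\varrho}x).$$
By (4), it does not depend on $\varrho$. The map $m$ is normal on each $B_\varrho$, and $m(1)=\Omega$. Also by (4),
$$\|m(x)\|\le\varrho^D\|x\|,\qquad\|\Theta(\alpha_\delta x)-\delta^Lm(x)\|\le(\delta\varrho)^D\|x\|\quad(\delta\varrho\le1). \tag{11}$$

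The real vector spaces $\{m(x):x=x^*\in B_\varrho\}$ increase with $\varrho$ and have bounded dimension. Fix $\varrho\ge3$ for which this space is maximal, and call it $\mathcal V$.

The cuts $\mathfrak c_\pm$ give a factorization
$$B_\varrho=\mathcal L\otimes\mathcal Z\otimes\mathcal R,\qquad\mathcal L=\mathcal N_{-\varrho}'\cap\mathfrak c_-,\quad\mathcal Z=F(\mathfrak c_-,\mathfrak c_+),\quad\mathcal R=\mathfrak c_+'\cap\mathcal N_\varrho .$$
Here $\mathcal Z$ is of type I, and $\mathcal R$ is of type III by (8). Let $\mathcal T$ be the linear span of the elementary tensors whose $\mathcal Z$-component has finite rank. It is a weakly dense $*$-subalgebra of $B_\varrho$.

A *filter* is a sequence
$$b_p=\sum_i t_i\,a_{\tau_i,p}\qquad(p\ge1),$$
where the sum is finite and $t_i\in\mathcal T$, $\tau_i\in(0,1]$ do not depend on $p$. Put $y_p=b_p^*b_p$ and $\varrho_p=\varrho e^{4\pi p}$. Then $b_p\in B_{\varrho_p}$. The Gaussian tail bound gives
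$$\|y_{p+1}-y_p\|\le8\Big(\sum_i\|t_i\|\Big)^2e^{-p^2/(8\tau^2)},\qquad\tau=\max_i\tau_i . \tag{12}$$
By (11), $m(y_p)$ converges in $\mathcal V$.

**Lemma 8.** There is a filter with $\lim_p m(y_p-1)=0$.

**Proof.** Let $\mathcal C\subset\mathcal V$ be the set of limits $\lim_p m(y_p)$ over all filters. We must show that $\Omega\in\mathcal C$.

The set $\mathcal C$ is convex. To see this, choose isometries $s,\tilde s\in\mathcal R$ with orthogonal ranges. For filters $b,\tilde b$ and $\lambda\in[0,1]$, the sequence $\sqrt\lambda\,s\,b_p+\sqrt{1-\lambda}\,\tilde s\,\tilde b_p$ is a filter. Its absolute square is $\lambda y_p+(1-\lambda)\tilde y_p$.

Next consider a one-term filter $t\,a_{\tau,p}$ and let $\tau\to0$. The cocycle is strongly continuous and $v_0=1$, so $a_{\tau,1}\to1$ strongly. Hence $m(y_1)\to m(t^*t)$. By (11) and (12), $\sum_{p\ge1}\|m(y_{p+1}-y_p)\|\to0$. Thus $m(t^*t)\in\overline{\mathcal C}$.

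By Kaplansky's density theorem, $\overline{\mathcal C}$ contains $m(y)$ for every positive $y\in B_\varrho$. In particular it contains $m(1+x)$ for all self-adjoint contractions $x\in B_\varrho$. These vectors form a neighbourhood of $\Omega$ in $\mathcal V$. A convex set in finite dimensions has the same interior as its closure, so $\Omega\in\mathcal C$. ∎

### 6.2 Proof of Proposition 3

Fix the filter of Lemma 8. For small $\delta=e^{-\ell}$, let $p$ be the largest integer with $8\delta\varrho_p\le1$. Since $4\pi<20$, this $p$ satisfies the hypotheses of Proposition 7.

*Step 1: replacing the filter by a unitary.* Put $y_0=0$ and apply (11) to each difference $y_j-y_{j-1}$. This gives
$$\|\Theta(\alpha_{8\delta}y_p)-\Omega\|\le\|m(y_p)-\Omega\|+\sum_{j=1}^p(8\delta\varrho_j)^D\|y_j-y_{j-1}\|\le C_D\delta^D .$$
For the last inequality, (12) shows that $\sum_j\varrho_j^D\|y_j-y_{j-1}\|$ converges and that $\|m(y_p)-\Omega\|\le C_De^{-p^2/10}$.

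By (5), the functionals of $\alpha_{8\delta}(b_p)\Omega$ and $\Omega$ on $B_1'$ differ in norm by at most $C_D\delta^D$. Apply (6) and dilate by $\frac18$. We obtain a unitary $V\in B_{1/8}$ with
$$\|V\Omega-\alpha_\delta(b_p)\Omega\|\le C_D\delta^{D/2}. \tag{13}$$
We choose the cut
$$\mathfrak c=V^*\alpha_\delta(\mathfrak c_-)\,V\quad\text{in }[-\tfrac18,\tfrac18].$$

*Step 2: the three legs.* Use the notation of §5.3. Up to translation, the factors $F_{0,0},G_{0,0},G_{0,1}$ correspond to $(\delta_1,\delta_2)=(\delta,\delta),(2\delta,\delta),(\delta,2\delta)$.

Put $V_i=\beta_i(\alpha_{1/\delta}V)$. These unitaries are localized in $[-\frac14,\frac14]$ and $[\frac34,\frac54]$. Each normalizes the cut at the other endpoint. The leg in question is therefore
$$(V_1V_2)^*E\,(V_1V_2),\qquad E=F(\beta_1\mathfrak c_-,\beta_2\mathfrak c_-)=\beta_1(\mathcal Z)\otimes F .$$
It suffices to find a projection of small rank in $E$ that nearly fixes $V_1V_2\Omega$.

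By (13), locality and the bound $\|b_p\|\le C_D$,
$$\|V_1V_2\Omega-\beta_1(b_p)\beta_2(b_p)\Omega\|\le C_D\delta^{D/2}.$$
The algebras $\beta_1(\mathcal R)$ and $\beta_2(\mathcal L)$ lie in $F$. The algebras $\beta_1(\mathcal L)$, $\beta_2(\mathcal Z)$ and $\beta_2(\mathcal R)$ commute with $E$. Expanding the filters into elementary tensors gives
$$\beta_1(b_p)\beta_2(b_p)\Omega=\sum_j e_j'\,(z_j\otimes f_j)\,\Psi_j .$$
Here $e_j'\in E'$, $f_j\in F$, and $z_j\in\beta_1(\mathcal Z)$ has finite rank. Each $\Psi_j$ is a vector of the form treated in Proposition 7. The number of terms, the operator norms and the ranks of the $z_j$ are independent of $\delta$.

Let $P_j\in F$ be the projection that Proposition 7 gives for $\Psi_j$. Replacing each $\Psi_j$ by $P_j\Psi_j$ changes the sum by at most $C_D\delta^D$. The new sum is fixed by the join $P\in E$ of the range projections of the operators $z_j\otimes f_jP_j$. Therefore
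$$\operatorname{rank}P\le C_D\,\delta^{-C_1\sqrt D},\qquad\|(1-P)V_1V_2\Omega\|\le C_D\,\delta^{D/2}.$$

*Step 3: parameters.* Choose $D$ with $2C_1/\sqrt D\le\theta$. This is possible because $C_1$ is independent of $D$. Then take $\delta=c_D\eta^{2/D}$ with $c_D>0$ sufficiently small. The error is at most $\eta$, and the rank is at most $C_\theta\eta^{-\theta}$.

This proves Proposition 3 and completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Choose a nontrivial projection $e\in B([-1,-\frac12])$. There is a projection $f\in B([\frac12,1])$ with $\omega(ef)\ne\omega(e)\omega(f)$. Otherwise cyclicity would give $e\Omega=\omega(e)\Omega$, which is impossible because $\Omega$ is separating. Let $I_0>0$ be the mutual information of the outcomes of measuring $e$ and $f$ in the vacuum.

Move the origin to $N/2$. Fix $R\ge4$ and put $k=\lfloor\log_R(N/2)\rfloor$. For $1\le j\le k$, let $\mathsf X_j,\mathsf Y_j$ be the outcomes of the commuting projections $\alpha_{R^j}(e),\alpha_{R^j}(f)$. In any lattice, the $\mathsf X_j$ are measured to the left of the central bond and the $\mathsf Y_j$ to the right.

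Let $h>0$ be the smallest nonzero eigenvalue of $L$. By (4) and (5),
$$|\omega(x'x)-\omega(x')\omega(x)|\le(2/R)^h\|x'\|\,\|x\|\qquad(x\in B_{R^{j-1}},\ x'\in B_{R^j/2}').$$
Thus, in the vacuum, the joint law of $\mathsf X_j$ and $\mathsf X_{<j}$ is within $O(R^{-h})$ of a product law in total variation.

The conditional entropy of a binary variable is uniformly continuous in the joint law, independently of the conditioning alphabet. We may therefore fix $R$ large and $\varepsilon_0$ small so that every state within $\varepsilon_0$ of $\omega$ satisfies
$$H(\mathsf X_j\mid\mathsf X_{<j})-H(\mathsf X_j\mid\mathsf Y_j)\ge I_0/2\qquad(1\le j\le k).$$
The chain rule gives $I(\mathsf X_{\le k}:\mathsf Y_{\le k})\ge kI_0/2$.

On the other hand, the matrix product state has Schmidt rank at most $\chi$ across the central bond. So this mutual information is at most $2\log\chi$. The theorem follows with $\kappa=I_0/(4\log R)$. ∎
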